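\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ff}{\mathfrak{f}}
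\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Which varieties have a mirror at large volume?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which schemes have a Weinstein mirror. The category of coherent sheaves on a separated scheme $Y$ of finite type over $\QQ$ is the Fukaya category of a Weinstein pair if and only if the class of the diagonal in $G_0(Y\times Y)$ is a sum of external products. The pair can then be taken to be $\CC^N$, stopped at a Weinstein subdomain of the Fermat cubic, and any given finite Zariski cover is mirror to a cover by subdomains.

For microlocal sheaves twisted by a gerbe, the same criterion holds over every field of characteristic zero. If infinite cyclic covers are allowed, every $Y$ has such a mirror.
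\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To prove homological mirror symmetry \cite{Ko} for an algebraic variety $Y$, one must produce a symplectic manifold $X$ and an equivalence
\[
\Fuk(X)\cong\Coh(Y).
\]
At large volume, $X$ is a Weinstein manifold, possibly stopped along a Weinstein hypersurface at infinity. We call such an $X$ a \emph{Weinstein mirror} of $Y$, and ask which $Y$ have one.

The known answers proceed family by family. Toric varieties have mirrors by \cite{Ku,GPS3}. Gammage and Shende \cite{GS} constructed a mirror for each union of toric varieties $\mathbf T(\Phi)$ encoded by a fanifold $\Phi$, and matched Zariski restriction with restriction to Weinstein subdomains. There are also mirrors for log Calabi--Yau surfaces and type III degenerations of K3 surfaces \cite{HK1,HK2}, and for large classes of cluster varieties \cite{GL,Hl,HS}. These constructions start from a torus action, a toric model, or an atlas of tori.

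We show that existence depends on none of this structure. Write $G_0$ for the Grothendieck group of coherent sheaves. We say that $Y$ has \emph{decomposable diagonal} if
\begin{equation}\label{eq:diag}
[\cO_\Delta]\in\operatorname{im}\bigl(G_0(Y)\otimes G_0(Y)\xrightarrow{\ \boxtimes\ }G_0(Y\times Y)\bigr).
\end{equation}
Our main result, Theorem \ref{thm:main}, is that \emph{a separated scheme of finite type over $\QQ$ has a Weinstein mirror if and only if it has decomposable diagonal}. One family of mirrors suffices. The Fermat cubic $\{z_1^3+\dots+z_N^3=1\}$ has $3^N$ critical handles. Keeping a subset $S$ of them gives a Weinstein subdomain $H_S$, and \eqref{eq:diag} implies that
\[
\Fuk(\CC^N,H_S)\cong\Coh(Y)
\]
for some $N$ and $S$. Any finite collection of Zariski open sets can be matched with subsets of $S$ (Theorem \ref{thm:zariski}).

Condition \eqref{eq:diag} holds for the schemes $\mathbf T(\Phi)$. It also holds for their regluings and infinitesimal thickenings, for Schubert varieties, for arbitrary open subsets of all these, and for $Y\times\mathbb G_m$ with $Y$ arbitrary. The theorem thus carries the existence statement of \cite{GS}, with its Zariski functoriality, to the largest possible class of schemes over $\QQ$. On their own class the results of \cite{GS} remain more precise: their mirror is the one predicted by SYZ duality, whereas ours has large dimension and always has a stop.

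In Section \ref{sec:sketches} we introduce the combinatorial data behind our mirrors. A \emph{sketch} is a poset with a list of limit conditions on its diagrams. The main step of the article is to show that every finite cell dg category over $\QQ$ is presented by a sketch. There is an analogous result for ordinary algebras and universal localizations in \cite{NRS}. The idea of realizing chain complexes by spaces, in order to localize a Fukaya category geometrically, appears in \cite{LS}.

Section \ref{sec:B} treats the B-model. Here the two essential theorems are Efimov's: $\Coh(Y)$ is of finite type \cite{Ef1}, and the class of the diagonal is the obstruction to a finite cell structure \cite{Ef2}. We quote the first and include a proof of the second.

Section \ref{sec:A} turns a sketch into a subdomain of the Fermat cubic, using the K\"unneth and stop removal theorems of \cite{GPS2}. The necessity of \eqref{eq:diag} comes from the resolution of the diagonal in that paper; related restrictions on proper Fukaya categories were found in \cite{BC}. We assemble the mirror theorems in Section \ref{sec:hms}.

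In Section \ref{sec:general} we remove the two remaining hypotheses, now using microlocal sheaves as the A-model. A gerbe accounts for an arbitrary ground field of characteristic zero, and an infinite cyclic cover removes condition \eqref{eq:diag}. In Section \ref{sec:epilogue} we show that the dimension of a polarizable mirror cannot be bounded in terms of $\dim Y$.

\medskip
\noindent{\bf Categorical conventions.} Fields have characteristic zero, and schemes are separated and of finite type. Categories of modules and sheaves are dg categories, and all functors, limits and colimits are derived. Modules are covariant. As in \cite{GS}, $\Coh$ and $\Fuk$ denote the ind-completions of the bounded coherent derived category and of the $\ZZ$-graded partially wrapped Fukaya category. We identify the quotient of a compactly generated category by a set of compact objects with their right orthogonal. The Verdier quotient of the compact objects embeds fully faithfully in it \cite{Ne}.

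\section{Sketches}\label{sec:sketches}

Fix a finitely generated free abelian group $G$, a localization $R$ of $\QQ[G]$, and a group $\Gamma$ equal to $0$ or $\ZZ$. Until Section \ref{sec:general}, only the case $G=\Gamma=0$, $R=\QQ$ will be applied.

\subsection{Definitions}

\begin{definition}
A \emph{twisted poset} is a category $I$ whose objects form a poset $P$, such that $I(p,q)$ is a $G$-torsor if $p\le q$ and is empty otherwise, and composition is $G$-equivariant in each variable. Each element must be comparable to only finitely many others. We also require an action of $\Gamma$ on $I$, commuting with $G$, which is free on $P$ with finitely many orbits.
\end{definition}

When $G=\Gamma=0$, this is just a finite poset. Write $\Mod(I)$ for the modules over the $R$-linear category with morphism spaces $R\otimes_{\ZZ G}\ZZ I(p,q)$. Let $h_p$ be the module corepresenting $X\mapsto X(p)$. The undercategory $p/I$ is equivalent to $P_{\ge p}$, so a module restricts to an ordinary diagram on $P_{\geq p}$. For any subset $U\subset P_{>p}$ we may therefore set
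\[
\fib_{p,U}(X)=\fib\bigl(X(p)\to\lim\nolimits_U X\bigr).
\]
This functor is corepresented by a bounded complex of finite sums of modules $h_q$.

\begin{definition}
A \emph{sketch} $\fs=(I,\cR)$ is a twisted poset with a $\Gamma$-invariant set $\cR$ of pairs $(p,U)$ as above, called \emph{relations}. We write $\Mod(\fs)\subset\Mod(I)$ for the full subcategory on which $\fib_{p,U}$ vanishes for all $(p,U)\in\cR$.
\end{definition}

The terminology is Ehresmann's. The relation $(p,\emptyset)$ says that $X(p)=0$, and $(p,\{q\})$ says that $X(p)\to X(q)$ is invertible.

The category $\Mod(\fs)$ is a quotient of $\Mod(I)$ by compact objects. Let $\cT(\fs)\subset\Mod(\fs)$ be generated by the images of the $h_p$ under shifts and cones, without taking summands. Since the Verdier quotient embeds fully faithfully, each object of $\cT(\fs)$ is the image of a bounded complex of finite sums of the $h_p$.

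\subsection{Realizing a complex by a poset}

A \emph{labelled poset} is a finite poset $Q$ with a chosen minimal element $o$ and a functor $\varphi:Q\setminus\{o\}\to I$. We do not ask that $o$ lie below every element. A module $X$ gives a diagram $X^\varphi$ on $Q$, with $X^\varphi(q)=X(\varphi q)$ and $X^\varphi(o)=0$.

\begin{lemma}\label{lem:realize}
Let $E$ be a bounded complex of finite sums of the $h_p$. For $n\gg0$ there is a labelled poset such that $\Hom(E[n],X)\cong\lim_QX^\varphi$, naturally in $X\in\Mod(I)$.
\end{lemma}

\begin{proof}
Given a labelled poset and $p\in P$, let $Z(p)$ consist of $o$ and the pairs $(q,\gamma)$ with $q\ne o$ and $\gamma\in I(\varphi q,p)$. Order it by declaring $(q,\gamma)\le(q',\gamma')$ if $q\le q'$ and $\gamma=\gamma'\circ\varphi(q\le q')$, and $o<(q,\gamma)$ if $o<q$. Then $Z$ is a functor from $I$ to pointed posets, and $G$ acts freely away from $o$. Using normalized chains on nerves, define a module
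\[
C_Q(p)=R\otimes_{\ZZ G}C_*(|Z(p)|,o).
\]
A chain in $Z(p)$ other than $(o)$ is determined by a chain $q_0<\dots<q_j$ in $Q$ and an arrow $\varphi(q_j)\to p$. So $C_Q$ is a complex with one summand $h_{\varphi(q_j)}$ for each such chain in $Q$, and $\Hom(C_Q,X)$ is the standard complex computing $\lim_QX^\varphi$. It remains to arrange that $C_Q\cong E[n]$.

For $n\gg0$ the terms of $E[n]$ lie in homological degrees between $a$ and $2a-1$, for some $a\ge2$. Adding one summand at a time gives $0=E_0,\dots,E_r=E[n]$, where $E_{j+1}$ is the cone of a map $\alpha:h_p[m]\to E_j$ with $a-1\le m\le2a-2$. We construct inductively a labelled poset with $C_Q\cong E_j$ and with every $|Z(p)|$ $(a-1)$-connected. We start from $Q=\{o\}$.

Since $R$ is a localization of $\ZZ G$, the map $\alpha$ is an element of
\[
H_m(C_Q(p))=R\otimes_{\ZZ G}\widetilde H_m(|Z(p)|;\ZZ).
\]
For an $(a-1)$-connected space, the Hurewicz map is rationally surjective in degrees $\le2a-2$ \cite{KK}. So after multiplying $\alpha$ by a unit of $R$, which does not change its cone, we may represent it by a map $S^m\to|Z(p)|$. By simplicial approximation, this comes from an order-preserving map $s:\Sigma\to Z(p)$, where $\Sigma$ is the face poset of a triangulated sphere. Let $\bar s:\Sigma\to Q$ be its projection. When $\bar s(\sigma)\neq o$, write $s(\sigma)=(\bar s(\sigma),\gamma_\sigma)$.

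Put $Q'=Q\sqcup\Sigma\sqcup\{c\}$. The new inequalities are $c<\sigma$ for all $\sigma\in\Sigma$, and $q<\sigma$ whenever $q\le\bar s(\sigma)$. Label $\Sigma\sqcup\{c\}$ by the constant functor at $p$. For $q\neq o$, send $q<\sigma$ to $\gamma_\sigma\circ\varphi(q\le\bar s(\sigma))$. This defines a functor because $s$ preserves order.

The new poset $Z'(p')$ is obtained from $Z(p')$ by adding one copy of $\Sigma\sqcup\{c\}$ for each $\gamma\in I(p,p')$, forming the poset mapping cone of $\gamma\circ s$. Up to homotopy this attaches cells of dimension $m+1\geq a$, so connectivity is preserved. Moreover
\[
C_{Q'}/C_Q=h_p\otimes C_*(|Q'|,|Q|)\cong h_p[m+1],
\]
and the connecting map is $s_*[S^m]=\alpha$. Hence $C_{Q'}\cong E_{j+1}$.
\end{proof}

\begin{proposition}\label{prop:name}
Let $E\in\cT(\fs)$. For $n\gg0$ there is a sketch $\fs'$ containing $\fs$, and a new minimal element $*$, such that restriction $\Mod(\fs')\to\Mod(\fs)$ is an equivalence and $X(*)\cong\Hom(E[n],X)$ on $\Mod(\fs')$.
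\end{proposition}

We say that $*$ \emph{names} $E[n]$.

\begin{proof}
Lift $E$ to a complex and apply Lemma \ref{lem:realize}. Adjoin $Q\sqcup\{*\}$ to $P$. Put $*$ below all of $Q$, and for $p\in P$ put $p<q$ when $q\ne o$ and $p\le\varphi(q)$. Set $I'(p,q)=I(p,\varphi q)$, use trivial torsors within $Q\sqcup\{*\}$, and define composition using $\varphi$. Keep the old relations, and add
\[
(o,\emptyset),\qquad(\varphi(q),\{q\})\ \text{ for }q\ne o,\qquad(*,Q).
\]
Do the same for each $\Gamma$-translate.

The first two kinds of relation say that $X$ is left Kan extended from $P$ to $P\sqcup Q$, so that $X|_Q=X^\varphi$. The last says that $X$ is right Kan extended from there to $*$. The old relations involve only $X|_P$. So restriction is an equivalence, and $X(*)=\lim_QX^\varphi=\Hom(E[n],X)$.
\end{proof}

\subsection{Cell attachments}

To \emph{attach a cell} to a dg category is to adjoin freely a morphism whose differential is a given closed morphism. A \emph{$\Gamma$-cell category} over $R$ is obtained from finitely many free $\Gamma$-orbits of objects, with only scalar morphisms, by successively attaching finitely many free $\Gamma$-orbits of cells. We say \emph{finite cell} when $\Gamma=0$ and \emph{periodic cell} when $\Gamma=\ZZ$.

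\begin{theorem}\label{thm:sketch}
For each $\Gamma$-cell category $A$ over $R$, there is a sketch $\fs$ and a $\Gamma$-equivariant $R$-linear equivalence $\Mod(A)\cong\Mod(\fs)$ carrying the representable modules into $\cT(\fs)$.
\end{theorem}

\begin{proof}
If there are no cells, take a discrete poset. Suppose the claim holds for $A$, and let $A'$ be obtained by attaching an orbit of cells. We describe one cell; each step is to be performed for all its translates at once.

The attaching morphism gives a map $\alpha:x\to y$ between shifts of representable modules. An $A'$-module is an $A$-module $X$ with a nullhomotopy of $\alpha^*:\Hom(y,X)\to\Hom(x,X)$. Put $f=\fib(\alpha)\in\cT(\fs)$. The cofiber of $\alpha^*$ is $\Hom(f,X)$, so such a nullhomotopy is the same as a retraction of $\Hom(x,X)\to\Hom(f,X)$.

By Proposition \ref{prop:name}, and shifting $\alpha$ if necessary, we may assume that a minimal element $*$ names $f$. Adjoin an element $e$ lying above $*$ and comparable to nothing else, with no new relations. A module over the resulting sketch $\fs_1$ is an $A$-module $X$, an $R$-module $V=X(e)$, and a map $\Hom(f,X)\to V$. Those for which the composite
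\begin{equation}\label{eq:retract}
\Hom(x,X)\to\Hom(f,X)\to V
\end{equation}
is invertible are $A$-modules equipped with a retraction. They therefore form $\Mod(A')$.

Whenever we enlarge a sketch, the left adjoint of restriction sends $h_p$ to $h_p$, and so preserves $\cT$. It follows that the fiber of \eqref{eq:retract} is corepresented by an object of $\cT(\fs_1)$. Name a shift of this object by an element $*'$, and add the relation $(*',\emptyset)$. The resulting sketch presents $\Mod(A')$. The representable $A'$-modules are induced from $A$, so they lie in $\cT$.
\end{proof}

\subsection{Simplicial form}

Let $K$ be the poset of nonempty chains in $P$, ordered by inclusion, and let $|K|$ be the corresponding simplicial complex. Pulling back $I$ along $\max:K\to P$ gives a twisted poset $I_K$. For $\cF\in\Mod(I_K)$, $\sigma\in K$, and finite $U\subset P\setminus\sigma$, let $\fib_{\sigma,U}(\cF)$ be the total fiber of the cube
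\[
B\mapsto\cF(\sigma\cup B),\qquad B\subset U,
\]
where $\cF$ is zero on sets that are not chains. Let $\cR_K$ consist of the pairs $(\{p\},U)$ with $(p,U)\in\cR$, together with the pairs $(\sigma,\{v\})$ with $v\notin\sigma$, $\sigma\cup\{v\}\in K$ and $v<\max\sigma$.

\begin{lemma}\label{lem:simplicial}
Pullback along $\max$ identifies $\Mod(\fs)$ with the category of $\cF\in\Mod(I_K)$ such that $\fib_{\sigma,U}(\cF)=0$ for all $(\sigma,U)\in\cR_K$. The same holds after extending scalars from $R$.
\end{lemma}

\begin{proof}
The pairs $(\sigma,\{v\})$ say that $\cF$ inverts the arrows in the fibers of $\max$. The left Kan extension $(\max_!\cF)(p)$ is a colimit over the chains with maximum $\le p$. Those with maximum exactly $p$ are cofinal, by the adjunction $\sigma\mapsto\sigma\cup\{p\}$, and they have a least element $\{p\}$. So $(\max_!\cF)(p)=\cF(\{p\})$ for $\cF$ as above. Hence $\max^*$ is an equivalence from $\Mod(I)$ onto these $\cF$.

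For $\cF=\max^*X$ and $U\subset P_{>p}$, we have
\[
\lim_{\emptyset\ne B\subset U}\cF(\{p\}\cup B)=\lim_{B\text{ a nonempty chain in }U}X(\max B)=\lim\nolimits_UX.
\]
The first equality holds because extension by zero from a downward closed set is right Kan extension. The second is the full faithfulness just proved, applied to $U$. Thus $\fib_{\{p\},U}(\cF)=\fib_{p,U}(X)$.
\end{proof}

\section{B-model}\label{sec:B}

In this section $k$ is any field of characteristic zero.

\subsection{Finite type and the diagonal}

A category $\cC$ is of \emph{finite type} if $\cC\cong\Mod(A)$ for a dg algebra $A$ which is a homotopy retract of a finite cell algebra. Equivalently, $A$ is compact among dg algebras. This property is Morita invariant, and it implies that the diagonal bimodule is perfect \cite{TV}. We say that $\cC$ has \emph{decomposable diagonal} if this bimodule is perfect and its $K_0$ class is an integer combination of external products of compact objects.

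\begin{theorem}[{\cite[Thm.~1.4]{Ef1}}]\label{thm:hfp}
For every scheme $Y$ over $k$, the category $\Coh(Y)$ is of finite type.
\end{theorem}

\begin{lemma}\label{lem:diag}
The category $\Coh(Y)$ has decomposable diagonal if and only if \eqref{eq:diag} holds.
\end{lemma}

\begin{proof}
External product gives an equivalence $\Coh(Y)\otimes\Coh(Y)\cong\Coh(Y\times Y)$ \cite[Chap.~4, \S6.3]{GR}. Grothendieck duality $\mathbb D$ identifies the compact objects of $\Coh(Y)$ with their opposite category. For coherent complexes $E,E'$ we have
\[
\Hom_Y(E,E')=\Hom_{Y\times Y}(\cO_\Delta,\mathbb DE\boxtimes E').
\]
So the diagonal bimodule corresponds to $\cO_\Delta$, and external products correspond to external products.
\end{proof}

\subsection{Cell structures}

We work with dg categories on a fixed finite set of objects $O$, or equivalently with dg algebras under $k^O$. Call a functor between them \emph{finite} if it is equivalent to a finite composite of cell attachments. Finite functors are stable under pushout. Call a bimodule \emph{finite} if it is built from free bimodules by shifts and cones. We use three elementary facts.

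\begin{enumerate}
\item[(a)] If a map of $A$-bimodules $\cN\to\cN'$ has finite cone, then the map of tensor algebras $T_A(\cN)\to T_A(\cN')$ is finite. Indeed $T_A$ preserves pushouts, and $T_A(\cN)\to T_A(0)$ attaches one cell when $\cN$ is free of rank one.
\item[(b)] Inverting a closed morphism of degree zero is finite. One adjoins a left inverse, a right inverse, and the two homotopies.
\item[(c)] The diagonal bimodule of a finite cell category $B$ is finite. Indeed the kernel of $B\otimes_{k^O}B\to B$ is semifree on the cells.
\end{enumerate}

Let $\cC$ be of finite type, and choose any finite set $O$ of compact generators. Let $A$ be the dg category on $O$ with $\cC=\Mod(A)$. Both $k^O$ and the total algebra of $A$ are compact dg algebras, so $A$ is compact under $k^O$. Hence $A$ is a retract of a finite cell category on $O$ \cite[\S2]{Ef1}. The next lemma is the categorical form of Mather's trick \cite{Ma}.

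\begin{lemma}\label{lem:mather}
The category $A[t^{\pm1}]$ is equivalent to a finite cell category on $O$. There is also a periodic cell category $A^\infty$ on $O\times\ZZ$ with $\Mod(A^\infty)\cong\Mod(A)$, such that evaluation at $(a,n)$ corresponds to evaluation at $a$.
\end{lemma}

\begin{proof}
Choose $s:A\to B$ and $r:B\to A$ with $B$ finite cell and $rs\simeq\mathrm{id}$. Put $e=sr$. Let $\cN$ be the $B$-bimodule representing the functor $e_!$. It is induced from the diagonal along $e$ on one side, so it is finite by (c).

A $T_B(\cN)$-module is a $B$-module $X$ with a map $X\to e^*X$. At each object, this map is the action of the element $1\in\cN$. Let $B'$ be obtained from $T_B(\cN)$ by inverting these elements. By (a) and (b), $B'$ is finite cell.

A $B'$-module is a $B$-module with an isomorphism $X\cong r^*s^*X$. Equivalently, it is a pair $X\in\Mod(B)$, $X'\in\Mod(A)$ with isomorphisms $X\cong r^*X'$ and $X'\cong s^*X$. Eliminating $X$ leaves an $A$-module with an isomorphism $X'\cong s^*r^*X'=X'$, that is, an $A[t^{\pm1}]$-module. These equivalences commute with evaluation at the objects of $O$, so $B'\simeq A[t^{\pm1}]$.

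The cells of $B'$ are homogeneous for the grading by tensor degree in $\cN$. Unfolding this grading gives a periodic cell category $A^\infty$. Its modules are sequences $X_n\in\Mod(B)$ with isomorphisms $X_n\cong e^*X_{n+1}$. The same elimination identifies them with sequences of isomorphisms of $A$-modules, hence with $A$-modules.
\end{proof}

The following theorem is due to Efimov; see \cite{Ef2}, and \cite{Ra} for an exposition. We include a proof to keep the article self-contained.

\begin{theorem}\label{thm:wall}
A category $\cC$ of finite type is the module category of a finite cell category if and only if it has decomposable diagonal. Any finitely many compact objects may then be taken to be representable.
\end{theorem}

\begin{proof}
Necessity is (c). Conversely, choose $O$ to contain the given objects and all those occurring in a decomposition of the diagonal. The finite bimodules form a dense triangulated subcategory of the perfect ones. By Thomason's theorem \cite[Thm.~2.1]{Th}, membership in such a subcategory depends only on the class in $K_0$. So the diagonal bimodule of $A$ is finite.

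After the substitution $t\mapsto t+1$, the functor $A[t]\to A$ sending $t$ to $1$ becomes $T_A(A)\to T_A(0)$. It is finite by (a). Push it out along $A[t]\to A[t^{\pm1}]$, which universally inverts $t$ at each object. Since $t$ is already invertible in $A$, the pushout is $A$. Thus $A[t^{\pm1}]\to A$ is finite, and Lemma \ref{lem:mather} shows that $A$ is finite cell.
\end{proof}

\section{A-model}\label{sec:A}

In this section the coefficients are $\QQ$. Give $\CC^N$ its radial Liouville form, and write $\mu_3$ for the cube roots of unity.

\begin{theorem}\label{thm:A}
For $N\ge2$ there are Weinstein hypersurfaces $H_S\subset\partial_\infty\CC^N$, indexed by the subsets $S\subset\mu_3^N$, with linking disks $D_s$ indexed by $s\in S$, such that:
\begin{enumerate}
\item The assignment $S\mapsto H_S$ preserves unions and intersections. For $S'\subset S$, the hypersurface $H_{S'}$ is a Weinstein subdomain of $H_S$, and $\Fuk(\CC^N,H_{S'})$ is the quotient of $\Fuk(\CC^N,H_S)$ by the $D_s$ with $s\in S\setminus S'$.
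\item For every finite cell category $A$ over $\QQ$, there are $N$, $S$ and an equivalence
\[
\Fuk(\CC^N,H_S)\cong\Mod(A).
\]
Given representable modules $E_1,\dots,E_r$, we may arrange that they correspond, up to shift, to $D_{s_1},\dots,D_{s_r}$ for distinct $s_i\in S$.
\end{enumerate}
\end{theorem}

\subsection{Review of Weinstein pairs}

A \emph{Weinstein pair} $(W,H)$ is a Weinstein manifold of finite type with a possibly empty Weinstein hypersurface $H\subset\partial_\infty W$. We equip it with any grading and orientation data. Its Fukaya category is stopped at the core $\ff$ of $H$. The \emph{relative core} is the union of the core of $W$ with the cone over $\ff$.

A \emph{generalized cocore} is an object of the Fukaya category whose Lagrangian meets the relative core exactly once, transversally, at a smooth Lagrangian point. Cocores and linking disks are examples. After a generic deformation, the relative core of a Weinstein pair is mostly Lagrangian in the sense of \cite{GPS2}, and each component of its smooth Lagrangian locus has a generalized cocore. We use the following results of \cite{GPS2} about stopped Liouville manifolds with these two properties.

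\begin{enumerate}
\item[(F1)] Generalized cocores, one for each component, generate all Lagrangians under shifts and cones (Thm.~1.14). Two generalized cocores through the same component agree up to shift. Indeed, as in the proof of that theorem, the wrapping exact triangle identifies their images under the fully faithful stabilization functor with the same linking disk.
\item[(F2)] There is a fully faithful K\"unneth functor to the Fukaya category of a product, whose relative core is the product of the relative cores. It carries pairs of generalized cocores to generalized cocores (Thm.~1.5 and \S1.5).
\item[(F3)] Removing a mostly Legendrian part of the stop takes the quotient by its linking disks (Thm.~1.20).
\item[(F4)] For a Weinstein pair $(W,H)$, a negative pushoff of the diagonal is an object for $(W^-,H)\times(W,H)$, and it represents the diagonal bimodule (Prop.~1.6).
\end{enumerate}

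\begin{proposition}\label{prop:necessary}
The Fukaya category of a Weinstein pair has decomposable diagonal.
\end{proposition}

\begin{proof}
By (F1) and (F2), the object in (F4) is built from products of generalized cocores by shifts and cones. This is the argument for smoothness in \cite[Cor.~1.19]{GPS2}; we need only note that it takes no summands.
\end{proof}

\subsection{The Fermat cubic}

Let $H=\{\sum z_i^3=1\}\subset\CC^N$, with the restricted Liouville form. The locus in $H$ where all $z_i^3\in\RR_{\ge0}$ is the join of $N$ copies of $\mu_3$. Its top simplices are indexed by $\mu_3^N$. The following description is classical, but we need it for this particular Liouville form.

\begin{lemma}\label{lem:fermat}
The function $|z|^2$ on $H$ is Morse. Its stable manifolds for the Liouville flow are the open simplices of this join.
\end{lemma}

\begin{proof}
The Liouville field is a constant multiple of the gradient of $|z|^2$. At a critical point, $\bar z_i=cz_i^2$ for all $i$ and some $c\in\CC$. Multiplying by $z_i$ and summing gives $c=|z|^2>0$. So if $m$ coordinates are nonzero, they all satisfy $z_i^3=1/m$. There is thus one critical point in each open simplex, with critical value $m^{1/3}$.

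By symmetry we may take the point to be $(a,\dots,a,0,\dots,0)$ with $a>0$. In tangent coordinates $w_i=u_i+\sqrt{-1}\,v_i$, the Hessian is a positive multiple of
\[
\sum_{i\le m}(3v_i^2-u_i^2)+\sum_{i>m}|w_i|^2\qquad\text{on}\qquad\sum_{i\le m}w_i=0.
\]
It is nondegenerate of index $m-1$, and negative definite on the tangent space of the simplex.

The flow commutes with $\mu_3^N$ and with complex conjugation. It therefore preserves their fixed loci, and hence each open simplex. By the Hessian computation, each simplex contains the stable manifold of its critical point. Every trajectory in a simplex is bounded and so lies in some stable manifold, which must be this one.
\end{proof}

Since $\sum z_i^3$ is homogeneous, radial projection embeds $H$ in the sphere. So a large Liouville domain in $H$ lies in a star-shaped hypersurface, and is a Weinstein hypersurface in $\partial_\infty\CC^N$.

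The critical points of index $N-1$ are exactly those on the top critical level. Fix disjoint standard handle neighborhoods of their stable disks \cite{CE}. Let $H_S$ be the union of the sublevel set $\{|z|^2\le N^{1/3}-\epsilon\}$ with the handles indexed by $S$. Its core consists of the top simplices in $S$ and all the simplices of lower dimension.

\subsection{Proof of Theorem \ref{thm:A}}

Part (1) follows from the construction and (F3).

For part (2), we first compute the case where all handles are present. By Lemma \ref{lem:fermat}, the relative core is then $\{z^3\in\RR_{\ge0}\}^N$. So the stopped manifold is the $N$-th power of $\CC$ with three stops.

The Fukaya category of one factor is $\Fun([1],\Mod\QQ)$, the category of arrows $X_0\to X_1$. Up to shift, its three linking disks are the three indecomposable objects, which corepresent
\[
X_0,\qquad X_1,\qquad\fib(X_0\to X_1).
\]
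(This is the case $M=\RR$, with one stop, of \cite[Thm.~1.1]{GPS3}.) Index the factors by a set $P$ with $N$ elements. By (F1) and (F2),
\[
\Fuk(\CC^N,H_{\mu_3^N})\cong\Fun(2^P,\Mod\QQ),
\]
and the linking disks are, up to shift, the products of those of the factors. Identify $\mu_3^N$ with the set of pairs $(\sigma,U)$ of disjoint subsets of $P$, by choosing $X_1$ on $\sigma$, the fiber on $U$, and $X_0$ elsewhere. Then $D_{(\sigma,U)}$ corepresents, up to shift, the total fiber $\fib_{\sigma,U}$ of the face $B\mapsto\cF(\sigma\cup B)$, $B\subset U$. By part (1),
\begin{equation}\label{eq:cube}
\Fuk(\CC^N,H_S)\cong\{\cF:2^P\to\Mod\QQ\ \mid\ \fib_{\sigma,U}(\cF)=0\text{ for all }(\sigma,U)\notin S\}.
\end{equation}

Now present $\Mod(A)$ by a sketch on a finite poset $P$, using Theorem \ref{thm:sketch}. By Proposition \ref{prop:name}, enlarge it so that distinct new elements $*_i$ name shifts of the $E_i$. That construction does not add the relations $(*_i,\emptyset)$. We may assume $|P|\ge2$.

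The set $K$ of nonempty chains is convex in $2^P$, so diagrams on $K$ are the same as diagrams on $2^P$ vanishing outside $K$. Let $S$ be the complement of
\[
\cR_K\cup\{(\sigma,\emptyset):\sigma\notin K\}.
\]
By Lemma \ref{lem:simplicial}, the category \eqref{eq:cube} is $\Mod(A)$. Finally, $s_i=(\{*_i\},\emptyset)$ belongs to $S$, and $D_{s_i}$ corepresents a shift of $X\mapsto X(*_i)$. \qed

\section{Homological mirror symmetry}\label{sec:hms}

We can now compare the two sides. The first statement involves no algebraic geometry.

\begin{theorem}\label{thm:categories}
For a category $\cC$ of finite type over $\QQ$, the following are equivalent:
\begin{enumerate}
\item $\cC$ is the Fukaya category of a Weinstein pair.
\item $\cC$ has decomposable diagonal.
\item $\cC\cong\Fuk(\CC^N,H_S)$ for some $N$ and $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:necessary} gives (1)$\Rightarrow$(2). Theorems \ref{thm:wall} and \ref{thm:A} give (2)$\Rightarrow$(3), and (3) is a special case of (1).
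\end{proof}

\begin{theorem}\label{thm:main}
Let $Y$ be a separated scheme of finite type over $\QQ$. There is a Weinstein pair $(W,H)$ with $\Fuk(W,H)\cong\Coh(Y)$ if and only if $Y$ has decomposable diagonal. In that case one may take $(W,H)=(\CC^N,H_S)$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{thm:categories} with Theorem \ref{thm:hfp} and Lemma \ref{lem:diag}.
\end{proof}

We turn to Zariski restriction. For pairs, the role of Viterbo restriction is played by passage to a subdomain of the stop.

\begin{theorem}\label{thm:zariski}
Let $Y$ over $\QQ$ have decomposable diagonal. Let $\cU$ be a finite collection of open subsets containing $\emptyset$ and $Y$, and closed under unions and intersections. There are $N$ and subsets $S(U)\subset\mu_3^N$, compatible with unions and intersections, and an equivalence
\[
\Fuk(\CC^N,H_{S(U)})\cong\Coh(U)
\]
of contravariant functors of $U\in\cU$.
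\end{theorem}

\begin{proof}
For $y\in Y$, let $Z_y$ be the smallest closed set containing $y$ whose complement lies in $\cU$. There are finitely many such sets $Z$. For each, let $E_Z$ be the pushforward of a compact generator of $\Coh(Z_{\mathrm{red}})$, which exists by Theorem \ref{thm:hfp}. Choose $(\CC^N,H_S)$ by Theorems \ref{thm:wall} and \ref{thm:A} so that the $E_Z$ are shifts of distinct linking disks $D_{s_Z}$. Put
\[
S(U)=S\setminus\{s_{Z_y}:y\notin U\}.
\]
For $U\in\cU$ we have $y\notin U$ exactly when $Z_y\subset Y\setminus U$. So this assignment preserves unions and intersections.

A coherent sheaf supported on $Y\setminus U$ has a finite filtration whose quotients are pushed forward from the reduced schemes $Z_y$ with $y\notin U$. Hence $\Coh(U)$ is the quotient of $\Coh(Y)$ by the corresponding $E_{Z_y}$. By Theorem \ref{thm:A}(1), the two functors in the statement are the same diagram of quotients of $\Coh(Y)$.
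\end{proof}

\begin{corollary}
If $U_\alpha\in\cU$ cover $Y$, then the subdomains $H_\alpha=H_{S(U_\alpha)}$ cover $H_S$, and
\[
\Fuk(\CC^N,H_S)\cong\varprojlim\Bigl(\prod_\alpha\Fuk(\CC^N,H_\alpha)\to\prod_{\alpha,\beta}\Fuk(\CC^N,H_\alpha\cap H_\beta)\to\cdots\Bigr).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:zariski} to Zariski descent for $\Coh$.
\end{proof}

This is the analogue for our mirrors of the local-to-global principle proposed in \cite{Se} and established for fanifolds in \cite{GS}.

\begin{example}\label{ex:linear}
Suppose $Y$ has a finite filtration by closed subsets whose successive differences, with their reduced structure, are open subschemes of affine spaces. Then $G_0(Y)\otimes G_0(Y')\to G_0(Y\times Y')$ is onto for every $Y'$, so \eqref{eq:diag} holds. For an open subscheme of affine space, surjectivity follows from homotopy invariance and localization. The general case follows by induction, using d\'evissage and the localization sequence. This is the usual argument for linear varieties; compare \cite{To}.

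The schemes $\mathbf T(\Phi)$ of \cite{GS} are filtered in this way by their torus orbits. So is any scheme obtained by gluing toric varieties along other isomorphisms of orbit closures, and so are Schubert varieties in split flag varieties. The class is closed under products, nilpotent thickenings, and passage to arbitrary open subsets.
\end{example}

\begin{example}
The diagonal of $\mathbb A^1$ is a principal divisor, so its class in $G_0$ is zero. The same follows for $Y\times\mathbb A^1$ and $Y\times\mathbb G_m$. Hence these schemes have Weinstein mirrors for \emph{every} $Y$ over $\QQ$.
\end{example}

\begin{example}\label{ex:CY}
Let $Y$ be smooth and projective with decomposable diagonal. Applying the Chern character shows that the cohomology class of the diagonal is a sum of products of algebraic classes. Hence $h^{p,q}(Y)=0$ for $p\ne q$. In particular, a smooth projective Calabi--Yau variety of positive dimension has no Weinstein mirror.
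\end{example}

\section{Arbitrary schemes and arbitrary fields}\label{sec:general}

Untwisted Fukaya categories are defined over $\ZZ$, so they cannot account for varieties with continuous moduli. Gammage and Shende observed that deforming the gluing of toric varieties corresponds to twisting microsheaves by a gerbe \cite[\S5]{GS}. We now show that such twists account for all moduli.

A \emph{sheaf model} is a real analytic manifold $M$, a closed conic subanalytic Lagrangian $\LL\subset T^*M$ lying over a compact subset of $M$, and a class $b\in H^2(M;k^\times)$. Write $\Sh_\LL(M;b)$ for the category of $b$-twisted sheaves of $k$-modules with microsupport in $\LL$. Here $\LL$ need not contain the zero section.

\begin{theorem}\label{thm:general}
Let $Y$ be a separated scheme of finite type over a field $k$ of characteristic zero.
\begin{enumerate}
\item There is a sheaf model with $\Sh_\LL(M;b)\cong\Coh(Y)$ if and only if $Y$ has decomposable diagonal.
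\item For every $Y$, there is a sheaf model and a $\ZZ$-cover $\widetilde M\to M$ such that the pulled back data satisfy $\Sh_{\widetilde\LL}(\widetilde M;\widetilde b)\cong\Coh(Y)$.
\end{enumerate}
If $k=\QQ$, then $b$ may be taken trivial in both statements.
\end{theorem}

\begin{proof}
We treat the two existence statements together, taking $\Gamma=0$ in case (1) and $\Gamma=\ZZ$ in case (2).

\medskip
{\bf Step 1: a cell category over $R$.} We find $R$ as in Section \ref{sec:sketches}, a homomorphism $R\to k$, and a $\Gamma$-cell category over $R$ whose modules with coefficients in $k$ form $\Coh(Y)$. If $k=\QQ$, then Section \ref{sec:B} provides this with $G=0$.

In general, descend $Y$ to a scheme $Y_0$ over a finitely generated subfield $k_0$. In case (1), choose $k_0$ so that the diagonal decomposes over it. Write $k_0=F(\theta)$, where $F=\QQ(t_1,\dots,t_d)$ is purely transcendental and $\theta\ne0$ has minimal polynomial $f$ over $F$. Put $R=F[x^{\pm1}]$, a localization of $\QQ[\ZZ^{d+1}]$, and map it to $k$ by $x\mapsto\theta$.

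Regard $Y_0$ as a scheme over $F$. By Theorem \ref{thm:hfp}, $\Coh(Y_0)=\Mod(A)$ with $A$ of finite type over $F$. The splitting $k_0\otimes_Fk=k\times k'$ gives
\[
\Mod(A\otimes_Fk)=\Coh(Y)\times\cC'.
\]
The polynomial $g=f(x)/(x-\theta)\in k_0[x]$ defines an endomorphism of each object of $A\otimes_FR$. After base change to $k$, it is invertible on the first factor and zero on the second.

In case (2), take $A^\infty\otimes_FR$ from Lemma \ref{lem:mather} and invert $g$ at every object. This is a periodic cell category by (b), and it has the required base change.

In case (1), the diagonal of $A$ need not decompose over $F$, and we correct it first. The splitting $k_0\otimes_Fk_0=k_0\times k''$ divides the $F$-linear $A$-bimodules into two factors. The diagonal $\Delta$ lies in the first. If $[\Delta]=\sum\pm[E_i\boxtimes_{k_0}E_i']$, then
\[
[\Delta]-\sum\pm[E_i\boxtimes_FE_i']=[\cN]
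\]
for a perfect bimodule $\cN$ in the second factor. Put $T=T_A(\cN)$. It is of finite type, because $A$ and $\cN$ are compact. The exact triangle
\[
T\otimes_A\cN\otimes_AT\to T\otimes_AT\to T
\]
shows that its diagonal class is induced from $[\Delta]-[\cN]$, and so decomposes. By Theorem \ref{thm:wall}, $T$ is Morita equivalent to a finite cell category containing the objects of $A$. Extend scalars to $R$ and invert $g$ at those objects.

A module with coefficients in $k$ over the result is an object $X\in\Coh(Y)$ with a map $\cN\otimes_AX\to X$. The left and right actions of $\theta$ on $\cN$ have invertible difference. So $\cN\otimes_AX$ lies in $\cC'$, and the space of such maps is contractible. We again obtain $\Coh(Y)$.

\medskip
{\bf Step 2: the manifold.} Apply Theorem \ref{thm:sketch}, extend scalars to $k$, and apply Lemma \ref{lem:simplicial}. This identifies $\Coh(Y)$ with the $I_K$-modules satisfying the relations $\cR_K$.

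The complex $|K|$ is locally finite. Replace $\Gamma$ by a subgroup of finite index so that distinct translates of a vertex are at least three edges apart. Then $|K|/\Gamma$ is a finite simplicial complex, with vertex set $V$ say, and the quotient map is injective on closed stars. Realize it as a union of faces of the standard simplex in $\RR^V$. Let $M\subset\RR^V$ be an open neighborhood which deformation retracts onto it. Let $\widetilde M\supset|K|$ be the corresponding $\Gamma$-cover.

The torsors of $I_K$, pushed forward along $G\to k^\times$, define a class $b\in H^2(M;k^\times)$. The $I_K$-modules are then the twisted sheaves on $\widetilde M$ which are supported on $|K|$ and locally constant on its open simplices.

\medskip
{\bf Step 3: the Lagrangian.} A covector $\xi$ is conormal to a simplex $\sigma$ when its coordinates $\xi_v$, $v\in\sigma$, have a common value $c$. For $U\subset V\setminus\sigma$, define a chamber $\LL_{\sigma,U}$ in this conormal bundle by
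\[
\xi_w<c\ \text{ for }w\in U,\qquad\xi_w>c\ \text{ for }w\notin\sigma\cup U.
\]
The chambers are open in the union of the conormals to the simplices, and their union is dense in it.

The standard simplex has normal slice $\prod_{w\notin\sigma}[0,\infty)$ along $\sigma$. In its coordinates $y_w$, the function $\xi-c$ is $\sum(\xi_w-c)y_w$. On one half-line, the microstalk at the origin is the stalk if $\xi_w>c$. If $\xi_w<c$, it is the fiber of the map from that stalk to the generic stalk. Taking the product over $w$, the microstalk along $\LL_{\sigma,U}$ is $\fib_{\sigma,U}$.

A sheaf supported on $|K|$ is locally constant on the open simplices exactly when its microsupport lies in their conormals. By involutivity, the microsupport is then the closure of the union of the chambers with nonzero microstalk. For these facts see \cite[Thm.~6.5.4, Props.~7.5.3 and 8.4.1]{KS}, and \cite[\S4]{GPS3} for unbounded complexes. They are local, so they are unaffected by the twist and the cover.

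Let $\LL$ be the closure of the union of those chambers whose index is not in the image of $\cR_K$. Then $\Sh_{\widetilde\LL}(\widetilde M;\widetilde b)$ is the category of Step 2, namely $\Coh(Y)$.

\medskip
{\bf Step 4: necessity in (1).} Given any sheaf model, choose a subanalytic Whitney triangulation whose conormals contain $\LL$ and for which the projection of $\LL$ is a finite subcomplex. Then $\Sh_\LL(M;b)$ is a quotient of the modules over the twisted face poset of that subcomplex, by the compact objects corepresenting certain microstalks \cite[\S4]{GPS3}. The normalized bar resolution decomposes the diagonal of a finite twisted poset. The diagonal of a quotient is the image of the diagonal, so it decomposes too. Now apply Lemma \ref{lem:diag}.
\end{proof}

\begin{remark}
When $b$ is trivial, these categories have a Floer-theoretic description. By \cite[Thm.~1.1]{GPS3}, which allows noncompact base manifolds, the category constructed above is the quotient of $\Fuk(T^*\widetilde M,\partial_\infty\widetilde\LL)$ by the cotangent fibers outside $|K|$. (The passage to opposite categories in that theorem is absorbed by Grothendieck duality.) For nontrivial $b$, we prove only the statement about sheaves, and make no comparison with Floer theory twisted by a B-field.
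\end{remark}

\section{Epilogue}\label{sec:epilogue}

One would like the mirror in Theorem \ref{thm:main} to have real dimension $2\dim Y$, as it does in the basic examples of \cite{GS}. This is impossible in general.

\begin{proposition}
The scheme $Y_c=\Spec\QQ[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$ has dimension zero and has a Weinstein mirror. For $c\ge1$ it has no mirror of dimension zero. Every polarizable Weinstein mirror of $Y_c$ has real dimension at least $c-1$.
\end{proposition}

\begin{proof}
A mirror exists by Example \ref{ex:linear}. A Weinstein pair of dimension zero is a finite set, whose Fukaya category is semisimple, while $\Coh(Y_c)$ is not. For a complete intersection local ring of codimension $c$, the bounded derived category has Rouquier dimension at least $c-1$ \cite{BIKO}. For a polarizable Weinstein pair of dimension $2n$, the Fukaya category has Rouquier dimension at most $\max(n,2n-3)$ \cite{BC}.
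\end{proof}

We do not determine the least dimension of a mirror, nor when the stop can be dispensed with. We also prove nothing in positive characteristic: characteristic zero is used both in Theorem \ref{thm:hfp} and in the Hurewicz argument of Lemma \ref{lem:realize}.

Finally, consider the passage from a large volume limit to a smooth compact mirror, proposed at the end of \cite{GS}. Such a deformation has been carried out for a large class of Batyrev pairs \cite{GHHPS} and for projective K3 surfaces \cite{HK2}; see also \cite{BH} for toric degenerations. Our results show where Weinstein geometry stops along the way. For a toric degeneration over $\QQ[[t]]$, every finite order neighborhood of the central fiber has a Weinstein mirror, by Example \ref{ex:linear}. A smooth projective Calabi--Yau fiber has neither a Weinstein mirror nor a sheaf model, by Example \ref{ex:CY}. It does have the periodic sheaf model of Theorem \ref{thm:general}(2). It would be interesting to relate that model to the compact mirror.

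\end{document}
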